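\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\Nov}[2]{\widehat{\Q #1}^{#2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cd}{cd}

\title[]{Algebraic fibrations of hyperbolic manifolds \\ in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type. By work of Agol (for $n=3$) and of Kielak (for $n>3$), a finite index subgroup of $\pi_1(M)$ maps onto $\Z$ with finitely generated kernel.

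We prove that, if $n\geq 4$, then $\Z$ may be replaced by $\Z^k$ for every $k$. More precisely, for $k\geq2$ a kernel of type $\FP_j(\Q)$ can be obtained if and only if $n\geq 2j+2$. It follows that in every dimension $n\geq4$ there are finitely generated Kleinian groups of the first kind whose geodesic flow is not ergodic, which settles a question left open by Dall'Ara, Frigerio and Had\v{z}iosmanovi\'c. The proof rests on a general dichotomy: in a RFRS group containing no copy of $\Z^2$, every $L^2$-Betti number of the kernel of an epimorphism onto $\Z^2$ is zero or infinite. We also deduce that no closed aspherical manifold with cubulated hyperbolic fundamental group fibres over the $2$-torus.
\end{abstract}

\maketitle

\section{Introduction}
In dimension three, finite generation puts severe restrictions on a Kleinian group. A hyperbolic $3$-manifold with finitely generated fundamental group is tame~\cite{Ago04,CG06}, and by a theorem of Canary~\cite{Can93} its geodesic flow is ergodic as soon as it is \emph{of the first kind}, i.e.~as soon as its limit set is the whole sphere at infinity. The same conclusion is classical for surfaces. In their study of the bounded cohomology classes defined by differential forms, Dall'Ara, Frigerio and Had\v{z}iosmanovi\'c~\cite{DFH} show that bounded closed $2$-forms inject into bounded cohomology exactly for manifolds of the first kind. Their argument simplifies when the geodesic flow is ergodic, and they point out in~\cite[Remark 4.11]{DFH} that in higher dimensions it is an open question whether finitely generated groups of the first kind always have this property.

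A natural place to look for counterexamples is among the normal subgroups of lattices, since a $\Z^k$-cover of a closed hyperbolic manifold is always of the first kind, while its geodesic flow is ergodic only for $k\leq 2$. This leads to a higher rank version of the virtual fibring problem. For $j\geq1$, we say that a group \emph{virtually $j$-fibres over $\Z^k$} if one of its finite index subgroups maps onto $\Z^k$ with kernel of type $\FP_j(\Q)$. This property is a commensurability invariant, and for $j=1$ the condition on the kernel is just finite generation. Closed hyperbolic $3$-manifold groups virtually $1$-fibre over $\Z$~\cite{Ago13}, but never over $\Z^2$. Our main theorem solves the problem in every rank $k\geq 2$ for closed arithmetic manifolds \emph{of simplest type}, i.e.~those defined by quadratic forms over totally real number fields. Such manifolds exist in every dimension.

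\begin{thm_intro}\label{main:thm}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and let $j\geq 1$, $k\geq 2$. Then $\pi_1(M)$ virtually $j$-fibres over $\Z^k$ if and only if $n\geq 2j+2$.

In particular, if $n\geq4$, then for every $k$ a finite index subgroup of $\pi_1(M)$ maps onto $\Z^k$ with finitely generated kernel.
\end{thm_intro}

Taking $k\geq3$, we get the following:

\begin{cor_intro}\label{flow:cor}
For every $n\geq 4$ and $k\geq 3$ there is a complete hyperbolic $n$-manifold of the first kind, quasi-isometric to $\mathbb{R}^k$, whose fundamental group is finitely generated and whose geodesic flow is not ergodic. In fact, the flow is totally dissipative.
\end{cor_intro}

Much is known about the case $k=1$. Explicit algebraic fibrations of hyperbolic manifolds of dimension at most $8$ were constructed in~\cite{JNW21,IMM24}. Kielak~\cite{Kie20} (for $j=1$) and Fisher~\cite{Fis24} (in general) proved that an infinite group of type $\FP_j(\Q)$ which is RFRS in the sense of Agol~\cite{Ago08} virtually $j$-fibres over $\Z$ exactly when its $L^2$-Betti numbers $\bt_i$ vanish for $i\leq j$. This applies to finite covers of the manifolds in Theorem~\ref{main:thm} (see~\cite{BHW11,LMP24}). In higher rank, the Rips construction~\cite{Rip82} yields finitely generated kernels in word hyperbolic groups built for that purpose, and Llosa Isenrich and Py~\cite{LP25} used complex Morse theory to obtain word hyperbolic groups mapping onto $\Z^2$ with kernel of type $\mathrm{F}_j$ but not $\mathrm{F}_{j+1}$. We are not aware of earlier results of this kind for real hyperbolic lattices.

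It is tempting to apply Kielak's theorem repeatedly, each time to the kernel produced by the previous step. The difficulty is that one then needs to know the $L^2$-Betti numbers of these kernels, which are geometrically infinite groups given by a non-explicit procedure. This is a real obstruction: in dimension three the first kernel is a surface group, and the process stops. We show that, in the absence of subgroups isomorphic to $\Z^2$, a process which survives two steps never stops.

\begin{thm_intro}\label{rfrs:thm}
Let $j\geq 1$, and let $G$ be a RFRS group of type $\FP_j(\Q)$ containing no copy of $\Z^2$. Then the following are equivalent:
\begin{enumerate}
\item $G$ virtually $j$-fibres over $\Z^2$;
\item $G$ virtually $j$-fibres over $\Z^k$ for every $k$;
\item $\bt_i([H,H])=0$ for every $i\leq j$ and every finite index subgroup $H\leq G$.
\end{enumerate}
\end{thm_intro}

By~\cite{Ago13}, this applies to a finite index subgroup of every \emph{cubulated} hyperbolic group, i.e.~of every word hyperbolic group acting properly and cocompactly on a CAT$(0)$ cube complex. For large $j$ condition (2) is ruled out by cohomological dimension, so Theorem~\ref{rfrs:thm} also provides an obstruction.

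\begin{cor_intro}\label{torus:cor}
A cubulated hyperbolic group admits no epimorphism onto $\Z^2$ with kernel of type $\FP_\infty(\Q)$. In particular, a closed aspherical manifold with cubulated hyperbolic fundamental group is not the total space of a fibre bundle over the $2$-torus.
\end{cor_intro}

All these results will be deduced from the following dichotomy, or rather from the statement about modules which underlies it (Proposition~\ref{modules:prop}).

\begin{thm_intro}\label{dichotomy:thm}
Let $P$ be a subgroup of a finitely generated RFRS group, and suppose that $P$ contains no copy of $\Z^2$. If $N$ is the kernel of an epimorphism $P\to\Z^2$, then
$$
\bt_i(N)\in\{0,\infty\}\qquad\text{for every } i\ .
$$
\end{thm_intro}

If $\bt_i(N)$ were finite and positive, the action of $P$ on the $L^2$-homology of $N$ would give two commuting invertible matrices over the Linnell division ring of $P$. After passing to a finite index subgroup, we expand their entries as Novikov series, for which traces make sense. Some power of the first matrix has a non-zero trace at some conjugacy class, and the second matrix forces the centralizer of that class to contain $\Z^2$. This use of traces is modelled on Stallings' proof of Gottlieb's theorem~\cite{Sta65}.

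A consequence is that the vanishing of $\bt_i$ passes from the kernels of finitely many characters to their intersection (Corollary~\ref{intersection:cor}). For a character dual to a totally geodesic hypersurface, the vanishing can be checked by a Mayer--Vietoris argument, and such characters are enough to prove Theorem~\ref{main:thm}.

\bigskip

Our arguments are homological, so they do not show that the kernels in Theorem~\ref{main:thm} are finitely presented when $j\geq2$. Also, abelian covers of closed manifolds carry no non-constant bounded harmonic functions~\cite{LS84}, hence the groups of Corollary~\ref{flow:cor} act ergodically on $\partial\Hn$, although not on $\partial\Hn\times\partial\Hn$. They do not settle the higher dimensional version of Ahlfors' measure conjecture.

\subsection{Plan of the paper}
Section~\ref{prelim:sec} collects the facts we need about $L^2$-Betti numbers and Novikov rings. In Section~\ref{novikov:sec} we prove a version of Kielak's theorem which keeps track of the characters involved, and we deduce a criterion for fibring in every rank. Section~\ref{dichotomy:sec} contains the proof of Theorem~\ref{dichotomy:thm}, and Section~\ref{hyperplanes:sec} deals with characters dual to hyperplanes. The remaining statements are proved in Section~\ref{proof:sec}.

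\section{Preliminaries}\label{prelim:sec}
All groups are countable, and a \emph{character} is a homomorphism to $\Z$.

\subsection{Towers}
For a group $H$, we set $H^\circ=\ker(H\to H_1(H;\Q))$. If $H$ is finitely generated, then $[H,H]$ has finite index in $H^\circ$. A group $G$ is \emph{RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of finite index normal subgroups with trivial intersection such that $G_m^\circ\leq G_{m+1}$ for every $m$.

\begin{defn}
A \emph{tower} for $G$ is a chain $G=K_0\geq K_1\geq\cdots$ of normal subgroups with trivial intersection such that, for every $m$, the group $G/K_m$ is finitely generated and virtually abelian, and $K_m/K_{m+1}$ is free abelian. A finite index normal subgroup $H\leq G$ is \emph{$m$-adapted} if it contains $K_m$ and $H/K_m$ is free abelian.
\end{defn}

A finitely generated RFRS group has the tower $K_{m+1}=G_m^\circ$. Every finite index subgroup containing $K_m$ contains an $m$-adapted subgroup. If $N\leq G$, then the groups $N\cap K_m$ form a tower for $N$, and $N\cap H$ is $m$-adapted in $N$ whenever $H$ is $m$-adapted in $G$.

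\subsection{$L^2$-Betti numbers}
A group $G$ with a tower is residually poly-$\Z$, so it satisfies the strong Atiyah conjecture~\cite{Sch00}. Therefore $\Q G$ embeds in its \emph{Linnell division ring} $\D(G)$, which has the following standard properties (see~\cite{Lin93} and~\cite[Chapter 10]{Luc02}).
\begin{itemize}
\item[(D1)] For every $L\leq G$, the division subring of $\D(G)$ generated by $\Q L$ is $\D(L)$, and $\bt_i(L)=\dim_{\D(L)}H_i(L;\D(L))$. The vanishing of $\bt_i$ is a commensurability invariant.
\item[(D2)] If $N\lhd P\leq G$, the subring $\D(N)P$ generated by $\D(N)$ and $P$ is the crossed product $\bigoplus_{Ng\in P/N}\D(N)g$. In particular, $\D(N)\cap\Q P=\Q N$.
\item[(D3)] If moreover $P/N$ is finitely generated and virtually abelian, then $\D(N)P$ is a Noetherian domain with Ore division ring of fractions $\D(P)$. If $P/N$ is finite, then $\D(N)P=\D(P)$.
\end{itemize}

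Let $N\lhd P\leq G$ be as in (D3), and let $C_\bullet$ be a free resolution of $\Q$ over $\Q P$. The formula $g(x\otimes c)=gxg^{-1}\otimes gc$ turns
$$
W_i(N)=H_i(N;\D(N))=H_i(\D(N)\otimes_{\Q N}C_\bullet)
$$
into a left $\D(N)P$-module, of dimension $\bt_i(N)$ over $\D(N)$. Modules of this kind are familiar from the study of the Thurston norm (see e.g.~\cite{FL19}).

\begin{lemma}\label{torsion:lemma}
Let $N\leq L\leq P$. Then $\bt_i(L)=0$ if and only if $W_i(N)$ is a torsion $\D(N)L$-module. In particular, $\bt_i(N)=0$ implies $\bt_i(L)=0$. If $L$ is of type $\FP_i(\Q)$, then $W_i(N)$ is finitely generated over $\D(N)L$.
\end{lemma}
\begin{proof}
Let $R=\D(N)L$. By (D2) we have $R=\D(N)\otimes_{\Q N}\Q L$, whence $W_i(N)=H_i(L;R)$ as $R$-modules. Since Ore localization is flat, $H_i(L;\D(L))=\D(L)\otimes_R W_i(N)$, and this vanishes exactly when $W_i(N)$ is torsion. The last statement holds because $R$ is Noetherian.
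\end{proof}

\subsection{Novikov rings}
Given a character $\psi$ of a group $H$, the \emph{Novikov ring} $\Nov{H}{\psi}$ consists of the formal sums $\sum_{h\in H}a_hh$, $a_h\in\Q$, whose support meets each set $\{\psi\leq c\}$ in finitely many elements. If $\psi=0$, this is just $\Q H$. The following criterion goes back to Sikorav and to Bieri and Renz~\cite{BR88}; see~\cite{Fis24} for rational coefficients.

\begin{thm}\label{sikorav:thm}
Let $H$ be of type $\FP_j(\Q)$, and let $\psi$ be a non-zero character of $H$. If $H_i(H;\Nov{H}{\psi})=H_i(H;\Nov{H}{-\psi})=0$ for every $i\leq j$, then $\ker\psi$ is of type $\FP_j(\Q)$.
\end{thm}

\section{Novikov expansions along a tower}\label{novikov:sec}
Throughout this section, $G$ is a group with a tower $(K_m)$. Kielak~\cite{Kie20} discovered that elements of $\D(G)$ become Novikov series after passing to a finite index subgroup. We need the character to vanish on a term of the given tower, so we include a proof of this variant. The idea of arguing with orders rather than with real characters is due to Okun and Schreve~\cite{OS24}.

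\subsection{Malcev--Neumann series}
Let $N\lhd P\leq G$, and suppose that $P/N$ is free abelian of finite rank. By an \emph{order} on $P/N$ we mean a translation invariant total order. Once an order is fixed, the formal sums $\sum_{p\in P/N}x_p$, $x_p\in\D(N)p$, with well-ordered support form a division ring~\cite{Neu49}. This ring contains $\D(N)P$, hence $\D(P)$ by (D3). The series corresponding to $x\in\D(P)$ is its \emph{expansion over $P/N$}, and the $x_p$ are its \emph{terms}. If $x\neq0$ and $x_0$ is its \emph{leading} (i.e.~first non-zero) term, then
\begin{equation}\label{geometric:eq}
x^{-1}=x_0^{-1}\sum_{r\geq0}(1-xx_0^{-1})^r\ ,
\end{equation}
where only finitely many products contribute to each term of the right-hand side. Writing $x=ab^{-1}$ with $a,b\in\D(N)P$, we see that $x$ has only finitely many leading terms as the order varies.

A ring homomorphism defined on a Linnell division ring is determined by its restriction to the group ring. This gives the following properties.
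\begin{itemize}
\item[(E1)] If $L\leq P$, the expansions of $x\in\D(L)$ over $P/N$ and over $L/(L\cap N)$ agree. In particular, all their terms lie in $\D(L)$.
\item[(E2)] Conjugation by an element normalizing $P$ and $N$ takes expansions for one order to expansions for the conjugate order.
\item[(E3)] Suppose that $N\leq L\leq P$, and that the order on $P/N$ is obtained lexicographically from orders on $P/L$ and $L/N$. Then the expansion over $P/N$ is computed by first expanding over $P/L$, and then expanding each term.
\end{itemize}

For $0\leq i\leq m$ we now define subsets $\F_i^m\subseteq\D(K_i)$. We set $\F_m^m=\Q K_m$. For $i<m$, an element $x\in\D(K_i)$ belongs to $\F_i^m$ if, for \emph{every} order on $K_i/K_{i+1}$, each term of its expansion has the form $yg$ with $y\in\F_{i+1}^m$ and $g\in K_i$. By (E2) and descending induction on $i$, the set $\F_i^m$ is a subring which is invariant under conjugation by $G$, contains $\Q K_i$ and (if $i<m$) $\F_{i+1}^m$, and is contained in $\F_i^{m+1}$. We put $\F_i=\bigcup_{m\geq i}\F_i^m$.

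\begin{lemma}\label{exhaust:lemma}
We have $\F_0=\D(G)$.
\end{lemma}
\begin{proof}
By (D1), it suffices to show that each $\F_i$ is a division ring. Since an element has finitely many leading terms, formula~\eqref{geometric:eq} implies the following:
\begin{itemize}
\item[($*$)] Let $0\neq x\in\F_i$. If every leading term of $x$ over $K_i/K_{i+1}$ has the form $yg$, where $y$ is a unit of $\F_{i+1}$ and $g\in K_i$, then $x$ is a unit of $\F_i$.
\end{itemize}
We first show, for all $i$ at once, that every non-zero $x\in\Q K_i$ is a unit of $\F_i$. We argue by induction on the size of the support, the case of size one being clear. After multiplying by a group element, we may assume that the support contains $1$ and some other element. Let $l\geq i$ be maximal such that $x\in\Q K_l$. The support of $x$ meets at least two cosets of $K_{l+1}$, so the leading terms of $x$ over $K_l/K_{l+1}$ have smaller support. By induction and ($*$), we get $x^{-1}\in\F_l\subseteq\F_i$.

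Induction on $m-i$, using ($*$) again, now shows that every non-zero element of $\F_i^m$ is a unit of $\F_i$.
\end{proof}

\subsection{From orders to characters}
Let $H$ be a finite index normal subgroup of $G$, with transversal $Q\ni1$. Then $\D(G)=\bigoplus_{q\in Q}\D(H)q$, and we denote by $\pi\colon\D(G)\to\D(H)$ the projection onto the summand $q=1$. For $x\in\D(G)$ we have
$$
qx=\sum_{q'\in Q}x_{qq'}\,q'\, ,\qquad x_{qq'}=\pi(qxq'^{-1})\ ,
$$
and $x\mapsto(x_{qq'})$ is a ring homomorphism from $\D(G)$ to a matrix ring over $\D(H)$. If $L\leq G$ and $g\in G$, applying (D3) to $L\cap H\lhd L$ we obtain
\begin{equation}\label{projection:eq}
\pi(\D(L)g)=\begin{cases}\D(L\cap H)h & \text{if } h\in Lg\cap H\ ,\\ 0&\text{if } Lg\cap H=\varnothing\ .\end{cases}
\end{equation}

\begin{prop}\label{expansion:prop}
Let $F\subseteq\D(G)$ be finite. Then the following holds for every sufficiently large $m$ and every $m$-adapted subgroup $H$. Let $B\subseteq\D(H)$ be the subring generated by $\Q H$ and by the $x_{qq'}$, where $x\in F$ and $q,q'\in Q$. There exist a character $\psi$ of $H$ vanishing on $K_m$ and ring homomorphisms
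$$
\iota_\pm\colon B\to\Nov{H}{\pm\psi}
$$
which restrict to the identity on $\Q H$. Moreover, if $N\lhd G$, $g\in G$ and $x\in F\cap\D(N)g$, then $\iota_\pm(x_{qq'})$ is supported in $Nqgq'^{-1}$.
\end{prop}
\begin{proof}
By Lemma~\ref{exhaust:lemma} we may assume that $F\subseteq\F_0^m$. We first show that $\pi$ preserves each $\F_i^m$. By (E1), if $x\in\D(K_i\cap H)g$ with $g\in K_i$, then all the terms of any expansion of $x$ over $K_i/K_{i+1}$ lie in $\D(H)g$. Such elements span $\D(K_i)$, so $\pi$ acts termwise on these expansions. Consider a term $yg$, with $y\in\F^m_{i+1}$ and $g\in K_i$. By~\eqref{projection:eq}, either $\pi(yg)=0$, or we may choose $g\in H$, in which case $\pi(yg)=\pi(y)g$. Our claim follows by descending induction on $i$. In particular, $B\subseteq\F_0^m\cap\D(H)$.

Let us fix an order on $K_i/K_{i+1}$ for every $i<m$. These orders induce a lexicographic order on the free abelian group $H/K_m$. By (E1) and (E3), all the terms of the expansion over $H/K_m$ of an element of $\F_0^m\cap\D(H)$ lie in $\Q H$.

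Write each $x_{qq'}$, $x\in F$, as $ab^{-1}$ with $a,b\in\D(K_m)H$, and let $Z\subseteq H/K_m$ be the union of the supports of the denominators. The positive differences of elements of $Z$ form a finite set whose rational convex hull does not contain $0$. Hence there is a character $\psi$ of $H/K_m$ which is strictly increasing on $Z$. By~\eqref{geometric:eq}, the expansion of $ab^{-1}$ has finitely many non-zero terms below each level of $\psi$. These terms lie in $\Q H$, so the expansion belongs to $\Nov{H}{\psi}$. Thus, expanding over $H/K_m$ defines $\iota_+$. Reversing all the orders, we obtain $\iota_-$.

Finally, let $x\in F\cap\D(N)g$. By~\eqref{projection:eq}, the element $x_{qq'}$ is zero or lies in $\D(N\cap H)h$ for some $h\in Nqgq'^{-1}\cap H$. By (E1), the terms of its expansion lie in $\D(N\cap H)h\cap\Q H$, which equals $\Q[N\cap H]h$ by (D2).
\end{proof}

\subsection{A criterion for fibring in every rank}

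\begin{lemma}\label{step:lemma}
Let $N\leq G$ be of type $\FP_j(\Q)$, with $\bt_i(N)=0$ for $i\leq j$. If $m$ is sufficiently large and $H$ is $m$-adapted in $G$, then there is a character $\psi$ of $H$ such that $\psi(K_m)=0$, $\psi(N\cap H)\neq0$, and $N\cap\ker\psi$ is of type $\FP_j(\Q)$.
\end{lemma}
\begin{proof}
Let $C_\bullet$ be a free resolution of $\Q$ over $\Q N$ which is finitely generated in degrees $\leq j$. The complex $\D(N)\otimes_{\Q N}C_\bullet$ is exact in these degrees, so it admits $\D(N)$-linear maps $h_i$ of degree one such that $\partial h_i+h_{i-1}\partial=\mathrm{Id}$ for $i\leq j$. With respect to bases of the $C_i$, they are given by right multiplication by matrices whose entries form a finite set $F\subseteq\D(N)$.

We apply Proposition~\ref{expansion:prop} to $F$, to the induced tower of $N$, and to $N'=N\cap H$, obtaining a ring $B$ and a character $\psi'$ of $N'$. Right multiplication by elements of $F$ preserves $\bigoplus_qBq=B\otimes_{\Q N'}\Q N$. Hence the $h_i$ restrict to $B$-linear maps of the subcomplex $B\otimes_{\Q N'}C_\bullet$. Extending scalars along $\iota_\pm$, we get
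$$
H_i(N';\Nov{N'}{\pm\psi'})=0\qquad\text{for } i\leq j\ .
$$
Since $H_0(N';\Q N')\neq0$, this implies $\psi'\neq0$, and $\ker\psi'$ is of type $\FP_j(\Q)$ by Theorem~\ref{sikorav:thm}. The character $\psi'$ factors through the subgroup $N'/(N\cap K_m)$ of the free abelian group $H/K_m$, so a non-zero multiple of $\psi'$ extends to $H/K_m$.
\end{proof}

\begin{prop}\label{criterion:prop}
Suppose that $G$ is of type $\FP_j(\Q)$, and that $\bt_i(K_m)=0$ for every $m$ and every $i\leq j$. Then $G$ virtually $j$-fibres over $\Z^k$ for every $k$.
\end{prop}
\begin{proof}
We construct, by induction on $k$, an integer $m$, a finite index subgroup $H\geq K_m$ and an epimorphism $\Phi\colon H\to\Z^k$ whose kernel $N$ contains $K_m$ and is of type $\FP_j(\Q)$. For $k=0$ we take $H=G$.

Given $\Phi$, Lemma~\ref{torsion:lemma} shows that $\bt_i(N)=0$ for $i\leq j$. Choose $m'\geq m$ large and an $m'$-adapted subgroup $H'$ of $G$ contained in $H$, and let $\psi\colon H'\to\Z$ be given by Lemma~\ref{step:lemma}. Since $\psi$ is non-zero on $N\cap H'$, the image of $(\Phi,\psi)\colon H'\to\Z^{k+1}$ has rank $k+1$. Its kernel $N\cap\ker\psi$ contains $K_{m'}$ and is of type $\FP_j(\Q)$.
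\end{proof}

\section{$L^2$-Betti numbers in corank two}\label{dichotomy:sec}
In this section we prove Theorem~\ref{dichotomy:thm}. It follows at once by applying the next proposition to the module $W_i(N)$.

\begin{prop}\label{modules:prop}
Let $G$ be a group with a tower which contains no copy of $\Z^2$, and let $N$ be the kernel of an epimorphism $\Phi\colon G\to\Z^2$. If a left $\D(N)G$-module $W$ has finite dimension over $\D(N)$, then $W=0$.
\end{prop}

\subsection{Proof of Proposition~\ref{modules:prop}}
Suppose that $W$ has a basis $w_1,\dots,w_b$ over $\D(N)$, with $b\geq1$. For $g\in G$ we write $gw_a=\sum_cA(g)_{ac}w_c$ with $A(g)_{ac}\in\D(N)$, and we consider the matrix $\rho(g)=g^{-1}A(g)$ over $\D(G)$. From the identity $A(gh)=gA(h)g^{-1}A(g)$ we get $\rho(gh)=\rho(h)\rho(g)$. Moreover, $\rho(g)$ is the identity matrix for $g\in N$. Thus the matrices $\rho(g)$ are invertible, depend only on $\Phi(g)$, and commute with each other. Choose $s,t\in G$ with $\Phi(s)=(1,0)$ and $\Phi(t)=(0,1)$. The entries of $\rho(s^{-1})$ lie in $\D(N)s$, and those of $\rho(t^{-1})$ lie in $\D(N)t$.

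We apply Proposition~\ref{expansion:prop} to the set of entries of $\rho(s^{\pm1})$ and $\rho(t^{\pm1})$, obtaining $H$, $\psi$ and $\iota_+$. Replacing each entry $x$ of $\rho(s^{-1})$ and $\rho(t^{-1})$ by the block $(\iota_+(x_{qq'}))$, we get commuting invertible matrices $S$ and $T$ over $\Nov{H}{\psi}$. Their rows and columns are indexed by the pairs $\alpha=(a,q)\in\{1,\dots,b\}\times Q$. Setting $d_\alpha=\Phi(q)$, we have
\begin{equation}\label{degrees:eq}
\begin{aligned}
\Phi&=(1,0)+d_\alpha-d_\beta\quad\text{on the support of } S_{\alpha\beta}\ ,\\
\Phi&=(0,1)+d_\alpha-d_\beta\quad\text{on the support of } T_{\alpha\beta}\ .
\end{aligned}
\end{equation}
In particular, for $r\geq1$ the diagonal entries of $T^r$ are supported in $\Phi^{-1}(0,r)$.

Let us denote by $\mu$ and $e_\alpha$ the first coordinates of $\Phi$ and $d_\alpha$. Fix $r\geq1$ and $\gamma\in H$ with $\Phi(\gamma)=(0,r)$, and let $[\gamma]$ be its conjugacy class in $H$. If $h$ commutes with $\gamma$, then $\mu(h)=0$, since otherwise $h$ and $\gamma$ would generate a copy of $\Z^2$. Therefore, the formula $\ell(h\gamma h^{-1})=\mu(h)$ defines a function $\ell\colon[\gamma]\to\Z$, and
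\begin{equation}\label{ell:eq}
\ell(hy)=\mu(h)+\ell(yh)\qquad\text{whenever } h,y\in H \text{ and } hy\in[\gamma]\ .
\end{equation}
For a matrix $Y$ over $\Nov{H}{\psi}$ of the same size as $T$, we denote by $Y_{\alpha\beta}(y)$ the coefficient of $y\in H$ in $Y_{\alpha\beta}$, and we define
$$
\Tr_\gamma(Y)=\sum_\alpha\sum_{y\in[\gamma]}Y_{\alpha\alpha}(y)\,z^{\ell(y)-e_\alpha}\ \in\ \Q[z,z^{-1}]\ .
$$
This sum is finite because $\psi$ is constant on $[\gamma]$. The same is true for the sums in the following computation, which uses~\eqref{degrees:eq} and~\eqref{ell:eq}:
\begin{align*}
\Tr_\gamma(SY)&=\sum_{\alpha,\beta}\ \sum_{hy\in[\gamma]}S_{\alpha\beta}(h)Y_{\beta\alpha}(y)\,z^{\ell(hy)-e_\alpha}\\
&=\sum_{\alpha,\beta}\ \sum_{yh\in[\gamma]}Y_{\beta\alpha}(y)S_{\alpha\beta}(h)\,z^{1+\ell(yh)-e_\beta}=z\,\Tr_\gamma(YS)\ .
\end{align*}
For $Y=T^rS^{-1}$ this reads $\Tr_\gamma(T^r)=z\Tr_\gamma(T^r)$, whence $\Tr_\gamma(T^r)=0$. Evaluating at $z=1$, we conclude that the coefficients of $\sum_\alpha(T^r)_{\alpha\alpha}$ add up to zero over every conjugacy class of $H$.

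Let now $\overline T$ be the image of $T$ under the ring homomorphism from $\Nov{H}{\psi}$ to the field of Laurent series $\Q(\!(u)\!)$ given by $h\mapsto u^{\psi(h)}$. We have just shown that $\overline T^{\,r}$ has trace zero for every $r\geq1$. Over a field of characteristic zero, this implies that $\overline T$ is nilpotent. But $\overline T$ is invertible and has positive size, a contradiction.\qed

\subsection{Intersections of kernels}
The next statement combines Proposition~\ref{modules:prop} with an elementary instance of the dimension theory of modules over crossed products (cf.~\cite{BG00}).

\begin{cor}\label{intersection:cor}
Let $G$ be a group with a tower which contains no copy of $\Z^2$, and let $\chi_1,\dots,\chi_r$, $r\geq1$, be characters of $G$. If $\bt_i(\ker\chi_a)=0$ for every $a$, then
$$
\bt_i(\ker\chi_1\cap\dots\cap\ker\chi_r)=0\ .
$$
\end{cor}
\begin{proof}
We argue by induction on $r$. We may assume that $r\geq2$ and that the $\chi_a$ are linearly independent. Let $N$ be the intersection of all the kernels, and put $L_a=\bigcap_{c\neq a}\ker\chi_c$ and $R_a=\D(N)L_a$ for $a=1,2$. Then $L_a/N\cong\Z$ and $L_1L_2/N\cong\Z^2$. By induction $\bt_i(L_a)=0$, so $W_i(N)$ is a torsion $R_a$-module by Lemma~\ref{torsion:lemma}. Since $R_a$ is a skew Laurent polynomial ring in one variable, $R_aw$ has finite dimension over $\D(N)$ for every $w\in W_i(N)$.

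Given $w$, let $u_1,\dots,u_p$ be a basis of $R_1w$. The $\D(N)L_1L_2$-module generated by $w$ is $R_2u_1+\dots+R_2u_p$, which is finite-dimensional. Proposition~\ref{modules:prop}, applied to the group $L_1L_2$, gives $w=0$.
\end{proof}

\section{Characters dual to hyperplanes}\label{hyperplanes:sec}
Let $X$ be a compact connected non-positively curved cube complex which is special in the sense of Haglund and Wise~\cite{HW08}, and let $G=\pi_1(X)$. The hyperplanes of $X$ are embedded, two-sided and $\pi_1$-injective; we fix a co-orientation on each of them. Consider the right-angled Artin group with one generator for each hyperplane, where two generators commute if the hyperplanes cross. Since $X$ maps to the corresponding Salvetti complex by a local isometry~\cite{HW08}, every combinatorial geodesic in $\widetilde X$ spells a geodesic word in this group.

Finite covers of $X$ are special, and their hyperplanes inherit co-orientations. A hyperplane $Y$ of such a cover defines, by counting crossings with sign, a character $\chi_Y$ of its fundamental group. We set $G_0=K_0=G$, $X_m=\widetilde X/G_m$, and
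\begin{equation}\label{tower:eq}
K_{m+1}=\bigcap_Y\ker\chi_Y\, ,\qquad G_{m+1}=\bigcap_Y\chi_Y^{-1}(2\Z)\ ,
\end{equation}
where $Y$ ranges over the hyperplanes of $X_m$. The following lemma is a form of Agol's theorem~\cite{Ago08} that right-angled groups are virtually RFRS.

\begin{lemma}\label{tower:lemma}
The group $G$ is RFRS, and $(K_m)$ is a tower for $G$.
\end{lemma}
\begin{proof}
Deck transformations permute hyperplanes, so by induction $G_m$ and $K_m$ are normal in $G$. The character dual to a hyperplane of $X_m$ restricts to a sum of characters dual to hyperplanes of $X_{m+1}$, hence the $K_m$ decrease. We also have $G_m^\circ\leq K_{m+1}\leq G_{m+1}$, and $G_m/K_{m+1}$ is free abelian of finite rank. We are thus left to show that $\bigcap_mG_m$ is trivial.

Suppose that $g\neq1$ lies in every $G_m$. Let $e_1\cdots e_l$ be a combinatorial geodesic from a vertex of $\widetilde X$ to its $g$-translate, and let $Y_a$ be the hyperplane of $\widetilde X$ dual to $e_a$. The partition of $\{Y_1,\dots,Y_l\}$ induced by the $G_m$-orbits gets finer with $m$, so we may fix $m$ for which it agrees with the one induced by $G_{m+1}$. Since $g\in G_{m+1}$, each class has even cardinality. Choose $a<b$ such that $Y_a$ and $Y_b$ are in the same class and $b-a$ is minimal, and take $\gamma\in G_{m+1}$ with $\gamma Y_a=Y_b$. The images $\overline Y_{a+1},\dots,\overline Y_b$ in $X_m$ are pairwise distinct.

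Let $v$ be the final vertex of $e_a$. We join $v$ to $\gamma v$ by following $e_{a+1}\cdots e_{b-1}$, then crossing $e_b$ if $\gamma v$ is on the other side of $Y_b$, and finally moving along one side of the carrier of $Y_b$. This last portion only meets hyperplanes which cross $Y_b$. Since $\gamma\in G_{m+1}$, the resulting loop in $X_m$ crosses every hyperplane an even number of times. As $\overline Y_b$ is embedded, $e_b$ cannot have been used, which means that $e_a$ and $e_b$ cross $\overline Y_b$ in opposite directions. For $a<c<b$, the first portion crosses $\overline Y_c$ once, so the last portion crosses it too, and $\overline Y_c$ crosses $\overline Y_b$. Therefore $e_a\cdots e_b$ spells a word $s^{\pm1}ws^{\mp1}$ in which every letter of $w$ commutes with $s$. This word is not geodesic, a contradiction.
\end{proof}

\begin{lemma}\label{hyperplane:lemma}
Let $Y$ be a hyperplane of $X$. If $\bt_i(G)=\bt_i(\pi_1(Y))=0$, then $\bt_i(\ker\chi_Y)=0$.
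\end{lemma}
\begin{proof}
We may assume that $\chi_Y\neq0$. Then $G$ is an HNN extension of $L=\pi_1(X\setminus Y)$ over $A=\pi_1(Y)$, and both $A$ and $L$ are contained in $N=\ker\chi_Y$. Setting $R=\D(N)G$, we have an exact Mayer--Vietoris sequence of left $R$-modules
$$
H_i(A;R)\to H_i(L;R)\to W_i(N)\to H_{i-1}(A;R)\ .
$$
Since $R$ contains the division rings $\D(A)$ and $\D(L)$, the homology modules of $A$ and $L$ with coefficients in $R$ are free, and their ranks are the $L^2$-Betti numbers of these groups. In particular, $H_i(A;R)=0$. On the other hand, $W_i(N)$ is torsion by Lemma~\ref{torsion:lemma}. Its free submodule $H_i(L;R)$ must then vanish, so the torsion module $W_i(N)$ embeds in the free module $H_{i-1}(A;R)$. Hence $W_i(N)=0$.
\end{proof}

\begin{prop}\label{special:prop}
Suppose that $G$ contains no copy of $\Z^2$. If $\bt_i$ vanishes for $G$ and for the fundamental group of every hyperplane of $X$, then $\bt_i(K_m)=0$ for every $m$.
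\end{prop}
\begin{proof}
The hypotheses pass to finite covers. By Lemma~\ref{hyperplane:lemma}, we have $\bt_i(\ker\chi_Y)=0$ for every hyperplane $Y$ of $X_m$. By Lemma~\ref{tower:lemma} we may apply Corollary~\ref{intersection:cor} to $G_m$, and we get $\bt_i(K_{m+1})=0$.
\end{proof}

\section{Proof of Theorems~\ref{rfrs:thm} and~\ref{main:thm}}\label{proof:sec}

\begin{proof}[Proof of Theorem~\ref{rfrs:thm}]
Assume (3), and consider the tower $K_{m+1}=G_m^\circ$ associated to a RFRS chain. For $i\leq j$ we have $\bt_i(K_m)=0$ when $m\geq1$, hence also when $m=0$ by Lemma~\ref{torsion:lemma}. Thus (2) follows from Proposition~\ref{criterion:prop}. Clearly (2) implies (1).

Let us now assume (1), and fix $i\leq j$ and a finite index subgroup $H\leq G$. We have to show that $\bt_i(H^\circ)=0$. If $H'\lhd H$ has finite index, then $H'^\circ\leq H^\circ$ and $H/H'^\circ$ is virtually abelian. By Lemma~\ref{torsion:lemma}, we may therefore replace $H$ with $H'$, and assume that there is an epimorphism $H\to\Z^2$ whose kernel $L$ is of type $\FP_j(\Q)$.

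Put $N=H^\circ$ and let $r$ be the rank of $H/N$, so that $L/N\cong\Z^{r-2}$. By Lemma~\ref{torsion:lemma}, any given $w\in W_i(N)$ lies in a finite-dimensional $\D(N)$-subspace $U$ which generates $W_i(N)$ over $\D(N)L$. The abelian group $H/N$ acts on the set of $\D(N)$-subspaces of $W_i(N)$, preserving sums and dimensions. Let $B_p\subseteq H/N$ and $B'_p\subseteq L/N$ be the balls of radius $p$ for some word metrics, and denote by $B_pU$ and $B'_pU$ the sums of the corresponding translates of $U$. There is $c$ such that $B_1U\subseteq B'_cU$, and by commutativity $B_pU\subseteq B'_{cp}U$ for every $p$. Hence
$$
\dim_{\D(N)}B_pU=O(p^{r-2})\ .
$$
If $\chi$ is a non-zero character of $H$, the number of elements of $B_p$ in $\ker\chi/N$ grows like $p^{r-1}$. For large $p$ the corresponding translates of $w$ are thus linearly dependent, so $w$ is a torsion element over $\D(N)\ker\chi$. By Lemma~\ref{torsion:lemma}, this proves that $\bt_i(\ker\chi)=0$. Applying Corollary~\ref{intersection:cor} to a basis of the group of characters of $H$, we conclude that $\bt_i(N)=0$.
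\end{proof}

We recall Fel'dman's theorem (see~\cite[Theorem 5.5]{Bie81}): if $H$ has finite rational cohomological dimension and maps onto $\Z^k$ with kernel $N$ of type $\FP(\Q)$, then $\cd_\Q H=\cd_\Q N+k$. A group of type $\FP_d(\Q)$ with $\cd_\Q\leq d$ is of type $\FP(\Q)$. Therefore,
\begin{equation}\label{cd:eq}
\text{if } \cd_\Q G\leq d\text{, then } G \text{ does not virtually $d$-fibre over } \Z^{d+1}\ .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{torus:cor}]
By~\cite[Theorem 1.1]{Ago13}, a cubulated hyperbolic group has a finite index subgroup $G$ which is the fundamental group of a compact special cube complex, say of dimension $d$. The group $G$ is RFRS and contains no copy of $\Z^2$. By~\eqref{cd:eq} and Theorem~\ref{rfrs:thm}, it does not virtually $d$-fibre over $\Z^2$. This gives the first statement.

If a closed aspherical manifold fibres over the $2$-torus, the induced homomorphism to $\Z^2$ has image of finite index. Its kernel is the fundamental group of a component of the fibre, which is again a closed aspherical manifold, so the kernel is of type $\FP_\infty(\Q)$.
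\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}]
By~\cite{BHW11}, the manifold $M$ contains finitely many closed immersed totally geodesic hypersurfaces whose lifts cut $\Hn$ into bounded pieces, and $\pi_1(M)$ acts properly and cocompactly on the CAT$(0)$ cube complex dual to these lifts. Moreover, the quotient $X$ of this complex by a suitable finite index subgroup $G\leq\pi_1(M)$ is special (see~\cite{BHW11} or~\cite[Theorem 1.1]{Ago13}). Hyperplane stabilizers are the stabilizers of the lifted hypersurfaces. Thus each hyperplane of $X$ has the fundamental group of a closed hyperbolic $(n-1)$-manifold.

The $L^2$-Betti numbers of a closed hyperbolic manifold vanish outside the middle dimension~\cite{Dod79}, and $G$ contains no copy of $\Z^2$. If $(K_m)$ is the tower~\eqref{tower:eq}, Proposition~\ref{special:prop} then gives
\begin{equation}\label{vanishing:eq}
\bt_i(K_m)=0\qquad\text{for every } m \text{ and every } i\neq\lfloor n/2\rfloor\ .
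\end{equation}
If $n\geq2j+2$, this covers all the degrees $i\leq j$, and $G$ virtually $j$-fibres over $\Z^k$ by Proposition~\ref{criterion:prop}.

Conversely, suppose that $n\leq2j+1$, i.e.~that $\lfloor n/2\rfloor\leq j$, and that $G$ virtually $j$-fibres over $\Z^k$ for some $k\geq2$. Type $\FP_j(\Q)$ is preserved by extensions, so $G$ virtually $j$-fibres over $\Z^2$. Since $G_m^\circ\leq K_{m+1}\leq G_m$, Theorem~\ref{rfrs:thm} and Lemma~\ref{torsion:lemma} show that~\eqref{vanishing:eq} also holds for $i=\lfloor n/2\rfloor$. But then $G$ virtually $n$-fibres over $\Z^{n+1}$ by Proposition~\ref{criterion:prop}, which contradicts~\eqref{cd:eq}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{flow:cor}]
Theorem~\ref{main:thm} provides a closed hyperbolic manifold $\Hn/\Gamma$ and a finitely generated normal subgroup $N\lhd\Gamma$ with $\Gamma/N\cong\Z^k$. The manifold $V=\Hn/N$ is quasi-isometric to $\mathbb{R}^k$. The group $N$ is infinite, so its limit set is a non-empty closed $\Gamma$-invariant subset of $\partial\Hn$, and $V$ is of the first kind.

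Since $k\geq3$, Brownian motion on $V$ is transient~\cite{LS84}; equivalently, the Poincar\'e series of $N$ converges at the exponent $n-1$ (see also~\cite{Ree81}). By the Hopf--Tsuji--Sullivan dichotomy~\cite[Chapter 8]{Nic89}, the geodesic flow of $V$ is totally dissipative, and it is not ergodic.
\end{proof}

\begin{thebibliography}{BHW11}

\bibitem[Ago04]{Ago04} I.~Agol, \emph{Tameness of hyperbolic $3$-manifolds}, arXiv:math/0405568.

\bibitem[Ago08]{Ago08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ago13]{Ago13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[BG00]{BG00} C.~J.~B.~Brookes and J.~R.~J.~Groves, \emph{Modules over crossed products of a division ring by a free abelian group I}, J. Algebra \textbf{229} (2000), 25--54.

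\bibitem[BHW11]{BHW11} N.~Bergeron, F.~Haglund and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. \textbf{83} (2011), 431--448.

\bibitem[Bie81]{Bie81} R.~Bieri, \emph{Homological dimension of discrete groups}, second edition, Queen Mary College Mathematical Notes, 1981.

\bibitem[BR88]{BR88} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. \textbf{63} (1988), 464--497.

\bibitem[Can93]{Can93} R.~D.~Canary, \emph{Ends of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. \textbf{6} (1993), 1--35.

\bibitem[CG06]{CG06} D.~Calegari and D.~Gabai, \emph{Shrinkwrapping and the taming of hyperbolic $3$-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 385--446.

\bibitem[DFH26]{DFH} G.~M.~Dall'Ara, R.~Frigerio and E.~Had\v{z}iosmanovi\'c, \emph{Bounded cohomology classes from differential forms}, arXiv:2604.16289.

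\bibitem[Dod79]{Dod79} J.~Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{77} (1979), 395--400.

\bibitem[Fis24]{Fis24} S.~P.~Fisher, \emph{Improved algebraic fibrings}, Compos. Math. \textbf{160} (2024), 2203--2227.

\bibitem[FL19]{FL19} S.~Friedl and W.~L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. \textbf{118} (2019), 857--900.

\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[IMM24]{IMM24} G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic manifolds that fibre algebraically up to dimension $8$}, J. Inst. Math. Jussieu \textbf{23} (2024), 609--646.

\bibitem[JNW21]{JNW21} K.~Jankiewicz, S.~Norin and D.~T.~Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021), 957--987.

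\bibitem[Kie20]{Kie20} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[Lin93]{Lin93} P.~A.~Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.

\bibitem[LMP24]{LMP24} C.~Llosa Isenrich, B.~Martelli and P.~Py, \emph{Hyperbolic groups containing subgroups of type $\mathrm{F}_3$ not $\mathrm{F}_4$}, J. Differential Geom. \textbf{127} (2024).

\bibitem[LP25]{LP25} C.~Llosa Isenrich and P.~Py, \emph{Groups with exotic finiteness properties and complex Morse theory}, J. Topol. \textbf{18} (2025).

\bibitem[LS84]{LS84} T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. \textbf{19} (1984), 299--323.

\bibitem[L\"uc02]{Luc02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

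\bibitem[Neu49]{Neu49} B.~H.~Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. \textbf{66} (1949), 202--252.

\bibitem[Nic89]{Nic89} P.~J.~Nicholls, \emph{The ergodic theory of discrete groups}, London Math. Soc. Lecture Note Ser. 143, Cambridge University Press, 1989.

\bibitem[OS24]{OS24} B.~Okun and K.~Schreve, \emph{Orders and fibering}, preprint, 2024.

\bibitem[Ree81]{Ree81} M.~Rees, \emph{Checking ergodicity of some geodesic flows with infinite Gibbs measure}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 107--133.

\bibitem[Rip82]{Rip82} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem[Sch00]{Sch00} T.~Schick, \emph{Integrality of $L^2$-Betti numbers}, Math. Ann. \textbf{317} (2000), 727--750; erratum, \textbf{322} (2002), 421--422.

\bibitem[Sta65]{Sta65} J.~Stallings, \emph{Centerless groups---an algebraic formulation of Gottlieb's theorem}, Topology \textbf{4} (1965), 129--134.

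\end{thebibliography}

\end{document}
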